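# Growth rates of linear groups: a Jørgensen–Thurston theorem and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge2$. We prove that the exponential growth rates of all finitely generated subgroups of $\mathrm{GL}_d$ with reductive Zariski closure, over all fields and all generating sets, form a well-ordered set of order type $\omega^\omega$. This answers questions of Fujiwara and Sela for lattices in semisimple Lie groups and for hyperbolic 3-manifold groups. We also show that the growth rates of the linear group $\mathbb Z^3\wr\mathbb Z$ are not well-ordered.

## 1. Introduction

Generating sets are finite, symmetric and contain $1$. Put
$$e(S)=\lim_n|S^n|^{1/n}=\inf_n|S^n|^{1/n},\qquad \xi(\Gamma)=\{e(S):S\text{ generates }\Gamma\}.$$
Throughout, $\Omega$ is an algebraically closed field of any characteristic. Algebraic groups are identified with their $\Omega$-points, and "simple" means connected and almost simple.

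### Previous results

Fujiwara and Sela [FS] proved an analogue of the Jørgensen–Thurston theorem on hyperbolic volumes. If $\Gamma$ is a non-elementary hyperbolic group, then $\xi(\Gamma)$ is well-ordered of order type at least $\omega^\omega$, and each value comes from finitely many generating sets up to automorphism. Fujiwara [F] extended well-ordering and finiteness to a class of equationally Noetherian acylindrically hyperbolic groups that includes rank one lattices. Both papers work inside one fixed group acting on a hyperbolic space.

The last section of [FS] asks the following.

1. Is the set of growth rates well-ordered, or does it at least have a minimum, for linear groups of exponential growth and for lattices in Lie groups?
2. Take the growth rates of all closed hyperbolic 3-manifold groups together. Is there a smallest one? Is this set well-ordered, and is its ordinal $\omega^\omega$?

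For linear groups that are not virtually solvable, Eskin–Mozes–Oh [EMO] proved uniform exponential growth in characteristic zero. Breuillard [Br2] proved $e(S)\ge1+c(d)$ over all fields. To my knowledge, it was not known whether $\xi(\mathrm{SL}_3(\mathbb Z))$ has a least element.

### New results

**Theorem A.** Let $d\ge2$. Let $\Theta_d$ be the union of the sets $\xi(\Gamma)$ over all $\Omega$ and all finitely generated $\Gamma\le\mathrm{GL}_d(\Omega)$ whose Zariski closure has reductive identity component. Then $\Theta_d$ is well-ordered, of order type $\omega^\omega$.

This covers all irreducible linear groups. Let $\mathcal S_d$ be the class of finitely generated Zariski-dense subgroups of simple algebraic groups of dimension at most $d$.

**Theorem B.** For every $\Gamma\in\mathcal S_d$, the set $\xi(\Gamma)$ has order type exactly $\omega^\omega$. Each real number is the growth rate of only finitely many isomorphism classes of pairs $(\Gamma,S)$ with $\Gamma\in\mathcal S_d$.

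**Corollary C.**

1. Let $\Gamma$ be a lattice in a nontrivial connected semisimple Lie group with finite centre and no compact factors. Then $\xi(\Gamma)$ is well-ordered. If $\Gamma$ is irreducible, the order type is $\omega^\omega$.
2. The growth rates of all closed hyperbolic 3-manifold groups form a well-ordered set of type $\omega^\omega$. The same holds for finite volume manifolds.

The reductivity hypothesis cannot be dropped, even for a single group.

**Theorem D.** The set $\xi(\mathbb Z^3\wr\mathbb Z)$ is not well-ordered, although $\mathbb Z^3\wr\mathbb Z$ embeds in $\mathrm{GL}_2(\mathbb R)$.

I do not decide whether $\xi(\Gamma)$ has a minimum for every linear group, and I do not treat lattices in general Lie groups.

Theorems A and B rest on two further results.

**Theorem E.** There are $c=c(d)>0$ and $R=R(d,k,\varepsilon)$ with the following property. Let $S$ generate a group $\Gamma\le\mathrm{GL}_d(\Omega)$ with no nontrivial virtually solvable normal subgroup. Then:

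- **(E1)** $e(S)\ge|S|^c$, that is, $|S^n|\ge|S|^{cn}$ for all $n$;
- **(E2)** if $|S|\le k$, then $\log e(S)\ge\frac1R\log|S^R|-\varepsilon$.

By (E2), a ball of bounded radius determines the growth rate up to a small error. By comparison with (E1), iterating the product theorem $|S^3|\ge|S|^{1+c}$ of [BGT, PS] gives no lower bound on $e(S)$.

**Theorem F.** If $\Gamma\in\mathcal S_d$ and $N$ is an infinite normal subgroup, then $e(S\bmod N)<e(S)$ for every generating set $S$.

This property is called growth tightness. It was proved for hyperbolic groups by Arzhantseva–Lysenok [AL] and for acylindrically hyperbolic groups by Ding–Yang [DY].

### Method and credit

The starting point is Skenderi's construction of Bishop–Jones semigroups [Sk1]; see also [Y] and the higher rank version for discrete groups [Sk2]. One selects a large part of an annulus whose elements share the same coarse data. One then corrects it by elements in general position, as in Abels–Margulis–Soifer [AMS]. Disjointness of shadows yields a tree with almost full exponential growth.

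Our groups need not be discrete at any one place, and our constants must not depend on the group. We therefore run this construction at all places of a global field at once, asking for alignment only on average. The coarse data become the Cartan projections at all places, and an entropy argument makes the selection. A height argument replaces the small cancellation separators of [FS].

The main external input is Breuillard's height gap theorem. The linear proof of escape from subvarieties, and general position with bounded overlaps, appear in Becker–Breuillard [BB]. The deduction of Theorems A and B from Theorems E and F follows the scheme of [FS].

In Sections 2–5, $C$ and $c$ are positive constants depending only on the dimension bound $d$, and "bounded" means bounded in terms of $d$. Further dependence is indicated, as in $C_M$.

## 2. Heights and shadows

### Heights

A *global field* $K$ will mean a number field or a finite extension of $k(z)$, where $k$ is any field. In the second case, places are taken trivial on $k$. The places $v$ carry weights $w_v>0$ satisfying the product formula. They are normalised so that the Weil height $h(x)=\sum_vw_v\log^+|x|_v$ is invariant under finite extensions.

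Put $\chi_v=1$ if $v$ is archimedean and $\chi_v=0$ otherwise. Then $\chi=\sum w_v\chi_v$ equals $1$ for number fields and $0$ for function fields. We use the standard facts
$$h(xy)\le h(x)+h(y),\quad h(x^N)=|N|h(x),\quad h(x+y)\le h(x)+h(y)+\chi\log2 .$$
Also, the roots of a nonzero polynomial of bounded degree with coefficients of height at most $H$ have height at most $C(H+\chi)$.

**Theorem 2.1** (Breuillard [Br1, Corollary 1.7 of the arXiv version]). There are $N_1(n)$ and $c(n)>0$ with the following property. If a finite set $F\subset\mathrm{GL}_n(\overline{\mathbb Q})$ contains $1$ and generates a group that is not virtually solvable, then some element of $F^{N_1}$ has an eigenvalue of height greater than $c(n)$.

**Lemma 2.2.** Consider boundedly many polynomial equations of bounded degree in boundedly many unknowns, with coefficients in $\overline K$ of height at most $H$. If they have a solution in some extension field, they have one in $\overline K$ whose coordinates have height at most $C(H+\chi)$.

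*Proof.* Let $\mathbf a$ denote the tuple of coefficients. We claim there is a finite set $\mathcal P\subset\mathbb Z[\mathbf a,X]$, depending only on the bounds, such that over any algebraically closed field every solvable system has a solution each of whose coordinates is a root of some nonzero $P(\mathbf a,\cdot)$ with $P\in\mathcal P$.

If not, take an ultraproduct of counterexamples along an exhaustion of $\mathbb Z[\mathbf a,X]$ by finite sets. This is a solvable system with no solution algebraic over the field generated by its coefficients, contradicting the Nullstellensatz. The claim and the bound on roots give the lemma. ∎

### Chevalley groups

We use standard facts from [St]. Let $G$ be simple, simply connected and split over the prime field, with $\dim G\le d$. Let $B=TU$ be a Borel subgroup. Let $\pi_j:G\to\mathrm{SL}(V_j)$ be the irreducible representation whose highest weight is the fundamental weight $\varpi_j$. Its dimension is bounded. Write $\pi=\pi_1$ and $V=V_1$.

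Fix a basis of weight vectors in $V_j$. Let $e_j$ be the highest one, and $e_j^*$ its coordinate form. In characteristic $0$ we use a basis of an admissible lattice, chosen once for each root system. In characteristic $p$ we use a basis over $\mathbb F_p$. Root elements act by
$$\pi_j(x_\beta(y))=\sum_my^mX_\beta^{(m)},$$
where $X_\beta^{(m)}$ raises weights by $m\beta$ and has bounded integer entries, or entries in $\mathbb F_p$.

At a non-archimedean place, use the maximum norm and put $\mathcal K_v=G(\mathcal O_v)$. At an archimedean place, put $K_v=\mathbb C$, let $\mathcal K_v$ be the standard maximal compact subgroup, and use a fixed $\mathcal K_v$-invariant Hermitian norm. In both cases $\mathcal K_v$ acts isometrically, and
$$G(K_v)=\mathcal K_vB(K_v)=\mathcal K_vT^+\mathcal K_v,$$
where $T^+$ is defined by $|\beta(t)|_v\ge1$ for all roots $\beta>0$.

For $g\in G(K)$ put
$$\kappa_{v,j}(g)=\log\|\pi_j(g)\|_v,\qquad \operatorname{ht}_v(g)=\sum_j\kappa_{v,j}(g),\qquad \operatorname{ht}(g)=\sum_vw_v\operatorname{ht}_v(g).$$
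Each $\kappa_{v,j}$ is nonnegative and subadditive. It equals $\log|\varpi_j(t)|_v$, where $t\in T^+$ is the Cartan component of $g$. Hence $\operatorname{ht}_v(g^{-1})=\operatorname{ht}_v(g)$. Also $\operatorname{ht}_v\le C\kappa_{v,1}$, since $\varpi_1$ is a combination of all the simple roots with positive coefficients.

Thus the entries of $\pi_j(g)$ have height at most $\operatorname{ht}(g)+C\chi$. Conversely, if the entries of $\pi(g)$ have height at most $H$, then $\operatorname{ht}(g)\le C(H+\chi)$.

For a flag $\zeta=xB\in G(K)/B(K)$, put $\zeta_j=\pi_j(x)e_j$. Define
$$\sigma_{v,j}(g,\zeta)=\log\frac{\|\pi_j(g)\zeta_j\|_v}{\|\zeta_j\|_v},\qquad \delta_v(g,\zeta)=\sum_j\big(\kappa_{v,j}(g)-\sigma_{v,j}(g,\zeta)\big).$$
Each $\sigma_{v,j}$ is a cocycle. Each summand of $\delta_v$ is nonnegative, and $\delta_v(g,\zeta)\le2\operatorname{ht}_v(g)$. The flags $g\zeta$ with small $\delta_v(g,\zeta)$ form the *shadow* of $g$ at $v$.

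**Lemma 2.3.** If $g\zeta=g'\zeta'$, then
$$\operatorname{ht}_v(g^{-1}g')\le C\Big(\delta_v(g,\zeta)+\delta_v(g',\zeta')+\sum_j|\sigma_{v,j}(g,\zeta)-\sigma_{v,j}(g',\zeta')|+\chi_v\Big).$$

*Proof.* Write $g\zeta=kB$, $\zeta=k_1B$ and $\zeta'=k_2B$ with $k,k_1,k_2\in\mathcal K_v$. Then $k^{-1}gk_1=tu$ and $k^{-1}g'k_2=t'u'$ lie in $TU$, and $\log|\varpi_j(t)|_v=\sigma_{v,j}(g,\zeta)$. Since $e_j^*\circ\pi_j(tu)=\varpi_j(t)\,e_j^*\circ\pi_j(u)$, we get
$$\log\|e_j^*\circ\pi_j(u)\|_v\le\delta_v(g,\zeta)+C\chi_v .$$

Write $u=\prod_{\beta>0}x_\beta(y_\beta)$. Comparing weights gives
$$e_j^*\big(\pi_j(u)X^{(1)}_{-\beta}e_j\big)=\langle\varpi_j,\beta^\vee\rangle y_\beta+Q_{j,\beta}.$$
Here $Q_{j,\beta}$ is a polynomial of bounded degree in the $y_\gamma$ with $\gamma$ lower than $\beta$ in the root order. Its coefficients are bounded integers or lie in $\mathbb F_p$.

Coroots are primitive in the coroot lattice, so the integers $\langle\varpi_j,\beta^\vee\rangle$ have greatest common divisor $1$. Taking an integer combination over $j$ and inducting on $\beta$, we get $\log^+|y_\beta|_v\le C(\delta_v(g,\zeta)+\chi_v)$. Hence $\operatorname{ht}_v(u)\le C(\delta_v(g,\zeta)+\chi_v)$, and similarly for $u'$.

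Finally, $\operatorname{ht}_v(t^{-1}t')\le C\sum_j\big|\log|\varpi_j(t^{-1}t')|_v\big|$ and $g^{-1}g'=k_1u^{-1}t^{-1}t'u'k_2^{-1}$. ∎

**Lemma 2.4.** Let $a\in G(K)$. Suppose the eigenvalues of $\pi(a)$ lie in $K$ and one of them has height $H>0$. Then there is a subspace $0\ne E\ne V$ such that, for $N\ge1$ and $u\in G(K)$ with $\pi(u)E\ne E$,
$$NH\le C\big(\operatorname{ht}(u)+\operatorname{ht}(a^{-N}ua^N)+\operatorname{ht}(a)+\chi\big).$$

*Proof.* Let $n=\dim V$. Since $\det\pi(a)=1$, every eigenvalue satisfies $\lambda^n=\prod_\mu(\lambda/\mu)$, the product being over all eigenvalues. So some ratio of eigenvalues has height at least $H$. Therefore the graph joining $\lambda$ and $\mu$ when $h(\lambda/\mu)<H/n$ is disconnected. Let $E$ be the sum of the generalised eigenspaces belonging to one component.

Let $\Phi(y)=\pi(a)^{-1}y\pi(a)$ on $\operatorname{End}V$. If $\pi(u)E\ne E$, then $\pi(u)$ has a nonzero component in a generalised eigenspace of $\Phi$ whose eigenvalue $\theta$ satisfies $h(\theta)\ge H/n$.

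Divide the minimal polynomial of $\Phi$ on the vector $\pi(u)$ by $X-\theta$. The quotient $Q$ is monic of bounded degree, and its roots are ratios of eigenvalues of $\pi(a)$. The matrix $y=Q(\Phi)\pi(u)$ is nonzero and satisfies
$$\theta^Ny=Q(\Phi)\pi(a^{-N}ua^N).$$
Comparing the heights of a nonzero entry proves the lemma. ∎

## 3. Good position

Now let $G=G_1\times\dots\times G_r$, where $r\ge1$, each $G_i$ is simple and simply connected over $\Omega$, and $\dim G\le d$. Let $Z$ be the centre. Bars denote images in $G/Z$. Call a finite symmetric set $S\ni1$ in $G$ *dense* if $\langle S\rangle$ has Zariski-dense projection to every $G_i$.

**Lemma 3.1.** For all $n,D$ there is $L$ with the following property. For every finite symmetric $S\ni1$ in $\mathrm{GL}_n(\Omega)$ there is $W\subset S^L$, with $|W|\le L$, such that every polynomial of degree at most $D$ vanishing on $W$ vanishes on $\langle S\rangle$.

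*Proof.* Let $L$ be the dimension of the space of such polynomials. Let $\mathcal P_m$ be the subspace vanishing on $S^m$. We have $P\in\mathcal P_{m+1}$ exactly when $P(s\,\cdot)\in\mathcal P_m$ for all $s\in S$. So the chain is constant once two consecutive terms agree, hence from $m=L$ on. The subspace $\mathcal P_L$ is cut out by at most $L$ evaluations. ∎

The next lemma is a variant of [Br1, Proposition 1.1] that holds in all characteristics.

**Lemma 3.2.** Let $S$ be dense. Without changing the isomorphism class of $(\langle\bar S\rangle,\bar S)$, we can replace $S$ by a dense set with the following properties. For each $i$ there are a global field $K_i\subset\Omega$, a number $H_i>0$ and an element $a_i\in S^C$ such that, in the factor $G_i$:

1. $S$ projects into $G_i(K_i)$, to elements with $\operatorname{ht}\le CH_i$;
2. $\chi\le CH_i$ for the field $K_i$;
3. the eigenvalues of $\pi(a_i)$ lie in $K_i$, and one of them has height $H_i$.

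*Proof.* We treat one factor at a time, and write $G$ and $S$ for that factor and the projection to it.

By the Bruhat decomposition, a bounded product of root elements parametrises all of $G$. So the closed set $\pi(G)$ is the image of a polynomial map of bounded degree in boundedly many variables. It is therefore cut out by polynomials of bounded degree $D$ [He]. Apply Lemma 3.1 to $\pi(S)$ and $D$, obtaining a bounded set $W\subset S^C$. By Burnside's theorem, $\pi(W)$ contains a basis of $\operatorname{End}V$.

*Choice of field.* Choose a bounded $m\ge N_1(\dim V)$ with $W^2\cup W^3\cup SW\subset S^m$, and consider the traces of $\pi(S^m)$. The trace form is nondegenerate. So the structure constants of our basis, and the coordinates of $\pi(S)$ in it, lie in the field generated by these traces. That field is infinite, because $\pi\langle S\rangle$ is infinite. There are thus two cases.

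- The characteristic is $0$ and all these traces are algebraic. Put $\overline K=\overline{\mathbb Q}$.
- Some trace $z$ is transcendental over the prime field. Extending $z$ to a transcendence basis, write $\Omega=\overline{k(z)}$, and put $\overline K=\Omega$.

Let $H$ be the largest height of an eigenvalue of an element of $\pi(S^m)$. The traces have height at most $C(H+\chi)$.

*Conjugation.* Apply Lemma 2.2, in the root parameters, to unknowns $w'\in G$ indexed by $w\in W$ and to the equations
$$\operatorname{tr}\pi(w_1'w_2')=\operatorname{tr}\pi(w_1w_2),\qquad \operatorname{tr}\pi(w_1'w_2'w_3')=\operatorname{tr}\pi(w_1w_2w_3).$$
We obtain a solution for which the entries of all $\pi(w')$ lie in $\overline K$ and have height at most $C(H+\chi)$.

By nondegeneracy of the trace form, $\pi(w)\mapsto\pi(w')$ extends to an algebra automorphism of $\operatorname{End}V$. This is conjugation by some $x\in\mathrm{GL}(V)$. If $P$ is one of the defining polynomials of $\pi(G)$, then $P(x\cdot x^{-1})$ vanishes on $\pi(W)$, hence on $\pi(G)$. So $x$ normalises $\pi(G)$ and induces an automorphism of $G/Z=\pi(G)/\text{scalars}$.

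For $s\in S$, the matrix $x\pi(s)x^{-1}$ is the unique solution $y$ of the linear system $\operatorname{tr}(y\pi(w'))=\operatorname{tr}\pi(sw)$, $w\in W$. So its entries lie in $\overline K$ and have height at most $C(H+\chi)$. Its finitely many preimages under $\pi$ lie in $G(\overline K)$.

In the first case, Theorem 2.1 applied to $x\pi(S)x^{-1}$ gives $H\ge c$. In the second case $\chi=0$, and $H>0$ because $h(z)>0$.

Now return to the product. Apply these automorphisms to $\bar S$, one in each factor, and take the full preimage in $G$. The new set is dense. The centre acts by roots of unity, which do not affect heights. Sufficiently large finite extensions $K_i$ then have the required properties. ∎

Assume from now on that $S$ is as in Lemma 3.2. Let $\mathcal F=\prod_iG_i(K_i)/B_i(K_i)$. For $g=(g_i)\in\langle S\rangle$, define the finitely supported vector
$$\kappa(g)=\big(w_v\,\kappa_{v,j}(g_i)/H_i\big)_{i,v,j},$$
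and define $\sigma(g,\zeta)$ for $\zeta\in\mathcal F$ in the same way. Using the $\ell^1$ norm, we now write
$$\operatorname{ht}(g)=\|\kappa(g)\|,\qquad \delta(g,\zeta)=\|\kappa(g)-\sigma(g,\zeta)\|\le2\operatorname{ht}(g).$$
The vector $\kappa(g)$ depends only on $\bar g$. Inequalities between vectors are meant coordinatewise. For a bounded $C_0$ we have
$$0\le\kappa(gg')\le\kappa(g)+\kappa(g'),\qquad \operatorname{ht}(s)\le C_0\quad(s\in S).\tag{3.1}$$
Summing Lemma 2.3 over places and factors shows that if $g\zeta=g'\zeta'$, then
$$\operatorname{ht}(g^{-1}g')\le C\big(\delta(g,\zeta)+\delta(g',\zeta')+\|\sigma(g,\zeta)-\sigma(g',\zeta')\|+1\big).\tag{3.2}$$
Lemma 2.4 gives a proper nonzero subspace $E_i$ of the representation $V^{(i)}$ of $G_i$ (the space $V$ of that factor) such that
$$uE_i\ne E_i\ \Longrightarrow\ N\le C\big(\operatorname{ht}(u)+\operatorname{ht}(a_i^{-N}ua_i^N)+1\big).\tag{3.3}$$

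Put $D_0=\max_i\dim V^{(i)}$. A *test function* is a function on one factor $G_i$ given by a polynomial of degree at most $D_0$ in the entries of the $\pi_j$. Let $D_1\le C$ bound the dimension of the space of test functions on each factor.

**Lemma 3.3.** For every $M$ there are $b_1,\dots,b_M\in S^{C_M}$ such that:

1. every nonzero test function vanishes at $b_m$ for fewer than $D_1$ indices $m$;
2. for all $x\in\langle S\rangle$ and $\zeta\in\mathcal F$,
$$\frac1M\sum_m\delta(x,b_m\zeta)\le\frac CM\operatorname{ht}(x)+C_M .$$

*Proof.* (1) Let $n_i$ be the dimension of the space of test functions on $G_i$. We choose the $b_m$ inductively, so that evaluations at any $n_i$ or fewer of them are linearly independent on that space.

For each $i$ and each set of fewer than $n_i$ earlier indices, pick a nonzero test function on $G_i$ vanishing at those points. The identity component of the Zariski closure of $\langle S\rangle$ is irreducible and surjects onto each $G_i$. So the product of all the chosen functions does not vanish identically on $\langle S\rangle$. By Lemma 3.1 it is nonzero at some point of $S^{C_M}$, which we take as $b_m$.

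(2) Fix a factor $G_i$ and a representation $\pi_j$. By (1) and Burnside's theorem, any $D_1$ of the matrices $\pi_j(b_m)$ span $\operatorname{End}V_j$. For each set $I$ of $D_1$ indices, express the matrix units as combinations of the $\pi_j(b_m)$ with $m\in I$. By Cramer's rule, the coefficients can be taken of height at most $C_MH_i$. Put
$$\gamma_v=C\chi_v+\max_m\operatorname{ht}_v(b_m)+\max\log^+|\text{coefficient}|_v .$$
Then $\sum_vw_v\gamma_v\le C_MH_i$.

Fix $v$. Some matrix unit $y$ satisfies $\|\pi_j(x)y\zeta_j\|_v\ge e^{-C\chi_v}\|\pi_j(x)\|_v\|\zeta_j\|_v$. Hence every $I$ contains an index $m$ with
$$\kappa_{v,j}(x)-\sigma_{v,j}(x,b_m\zeta)\le\gamma_v .$$
So this inequality fails for fewer than $D_1$ indices. For those indices the left side is at most $2\operatorname{ht}_v(x)$. Average over $m$, and sum over $v,j,i$ with weights $w_v/H_i$. ∎

## 4. Building the tree

**Proposition 4.1.** There are $c_0>0$ and $C$ depending only on $d$, and for each $\Lambda\ge1$ a number $N_0(d,\Lambda)$, with the following property. Let $N\ge N_0$, and let $A\subset\langle S\rangle$ be a finite set with
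$$\operatorname{ht}(g)\le\Lambda N,\qquad\|\kappa(g)-\kappa(g')\|\le c_0N\qquad(g,g'\in A).$$
Then for every finite $Y\subset\mathcal F$ there is $f\in S^{CN}$ with $|AfY|\ge\frac12|\bar A||Y|$.

*Proof.* We may assume that $A$ injects into $G/Z$. The constants are chosen in the order $c_0$, then $M$, then $N_0$. Step 3 fixes $c_0$ independently of $M$ and $\Lambda$.

Let $q=rD_0^2$, and let the sequence $i(1),\dots,i(q)$ list each factor $D_0^2$ times. Put $x_t=a_{i(t)}^N$. Choose $\beta_0,\dots,\beta_q$ independently and uniformly from the list $b_1,\dots,b_M$, and set
$$f=\beta_0x_1\beta_1\cdots x_q\beta_q,\qquad p_t=\beta_0x_1\cdots x_{t-1}\beta_{t-1}.$$
If $N_0$ is large, then $f\in S^{CN}$ and $2\sum_t\operatorname{ht}(\beta_t)\le c_0N$.

*Step 1: rigidity.* Call $f$ *rigid* if every $u\in G$ that preserves all the subspaces $p_tE_{i(t)}$ is central. We claim that this fails with probability at most $qD_1/M$.

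Fix $i$. Let $\mathcal A_t\subset\operatorname{End}V^{(i)}$ consist of the endomorphisms that preserve $p_sE_i$ for all $s\le t$ with $i(s)=i$. Let $\mathcal A_\infty$ consist of those that preserve every $G_i$-translate of $E_i$.

Suppose $i(t)=i$, and write $p_t=p'\beta_{t-1}$. Condition on $\beta_0,\dots,\beta_{t-2}$, which determine $p'$ and $\mathcal A_{t-1}$. Suppose there is $y\in\mathcal A_{t-1}\setminus\mathcal A_\infty$. Then for some $w\in E_i$ and some linear form $\phi$ vanishing on $E_i$, the function
$$x\mapsto\phi\big(\pi(p'x)^{-1}y\,\pi(p'x)w\big)$$
is nonzero on $G_i$. It is a test function, because $\det\pi(x)=1$. So $\mathcal A_t\subsetneq\mathcal A_{t-1}$ with conditional probability at least $1-D_1/M$.

If no step fails, then $\mathcal A_q=\mathcal A_\infty$, since $\dim\operatorname{End}V^{(i)}\le D_0^2$. The elements of $G_i$ that act through $\mathcal A_\infty$ form a closed normal subgroup. It is proper because $V^{(i)}$ is irreducible, so it is central. This proves the claim.

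*Step 2: alignment.* For $(g,\zeta)\in A\times Y$, put $x_0=g$ and
$$\Delta(g,\zeta)=\sum_{t=0}^q\delta\big(x_t,\ \beta_tx_{t+1}\cdots x_q\beta_q\zeta\big).$$
By Lemma 3.3, $\mathbb E\,\Delta(g,\zeta)\le C\Lambda N/M+C_M$. Choose $M$ and then $N_0$ so that this is at most $c_0N/4$, and so that $qD_1/M\le1/4$.

Call $(g,\zeta)$ *good* if $\Delta(g,\zeta)\le c_0N$. For each pair, with probability at least $1/2$ the pair is good and $f$ is rigid. So we can fix a rigid $f$ for which at least half of the pairs are good.

*Step 3: injectivity on good pairs.* Write $f=pz$, where $p$ is an initial string of the factors $\beta_0,x_1,\beta_1,\dots$. Let $\tau$ be the sum of $\kappa$ over the factors of $p$. Then
$$\sigma(gp,z\zeta)\le\kappa(gp)\le\kappa(g)+\tau .$$
For a good pair, the cocycle identity shows that the two outer terms differ in norm by at most $\Delta(g,\zeta)+2\sum_t\operatorname{ht}(\beta_t)\le2c_0N$.

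Suppose two good pairs satisfy $gf\zeta=g'f\zeta'$, and put $u=g^{-1}g'$. Applying (3.2) to $gp$ and $g'p$ gives
$$\operatorname{ht}(p^{-1}up)\le C(9c_0N+1).$$
Use this for $p=p_t$ and for $p=p_tx_t$. If $c_0$ is small in terms of $d$ and $N_0$ is large, then (3.3) forces $p_t^{-1}up_t$ to preserve $E_{i(t)}$. This holds for every $t$, so $u$ is central by rigidity. Hence $g=g'$, and then $\zeta=\zeta'$. ∎

Start from one flag and apply the proposition repeatedly. Each level of the resulting tree is at least $|\bar A|/2$ times as large as the previous one. Since $Z$ acts trivially on $\mathcal F$, it follows that if also $A\subset S^m$, then
$$e(\bar S)^{m+CN}\ge|\bar A|/2.\tag{4.1}$$

## 5. Proof of Theorem E

We need a large subset of a ball on which $\kappa$ is nearly constant. The number of places is not bounded, so the selection must not depend on the number of coordinates of $\kappa$.

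**Lemma 5.1.** Given $k,C_0,m_0$ and $\eta>0$, there is $R$ with the following property. Let $S$ generate any group, with $|S|\le k$, and let $\kappa:\langle S\rangle\to\ell^1$ satisfy (3.1). Then there are $m\ge m_0$ and $A\subset S^m$ such that
$$\operatorname{diam}\kappa(A)\le\eta m,\qquad \tfrac1m\log|A|\ge\tfrac1R\log|S^R|-\eta .$$

*Proof.* Choose $J$ so large that $\rho=2C_0/(\eta J)$ satisfies $\rho<1$ and $\rho\log k\le\eta/2$. Choose integers $m_0\mid m_1\mid\dots\mid m_J=R$ with
$$\log\big((m_j+1)^{k^{m_{j-1}}}+1\big)\le\eta m_j/2 .$$
Fix one word of length $R$ for each element of $S^R$. Choose one of these words uniformly, and cut it into consecutive blocks of length $m_j$. Let $X_j$ be a uniformly chosen block, and $[X_j]$ the group element it represents. Subadditivity and concavity of Shannon entropy give
$$\operatorname{Ent}([X_j])\ge\frac{m_j}R\log|S^R| .$$

The numbers $\alpha_j=\mathbb E\|\kappa([X_j])\|/m_j$ are non-increasing and lie in $[0,C_0]$. Fix $j$ with $\alpha_{j-1}-\alpha_j\le C_0/J$. Put $m=m_j$ and $X=X_j$.

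Let $\tau(X)$ be the sum of $\kappa$ over the consecutive sub-blocks of $X$ of length $m_{j-1}$. Then $\tau(X)\ge\kappa([X])$. The norm is additive on nonnegative vectors, so
$$\mathbb E\|\tau(X)-\kappa([X])\|=m(\alpha_{j-1}-\alpha_j)\le C_0m/J .$$
Call $X$ *bad* if $\|\tau(X)-\kappa([X])\|>\eta m/2$. This has probability at most $\rho$.

The vector $\tau(X)$ depends only on how often each word occurs as a sub-block. So it takes at most $(m+1)^{k^{m_{j-1}}}$ values. For each value $\tau$, let $A_\tau$ be the set of elements $[X]$ with $X$ not bad and $\tau(X)=\tau$. Then $\operatorname{diam}\kappa(A_\tau)\le\eta m$.

Condition on whether $X$ is bad and, if it is not, on $\tau(X)$. This gives
$$\operatorname{Ent}([X])\le\eta m/2+\rho m\log k+\log\max_\tau|A_\tau| .$$
Take $A$ to be the largest $A_\tau$. ∎

**Dense sets.** We first prove (E1) and (E2) for $\bar S$, where $S$ is dense. We may assume that $S$ is as in Lemma 3.2.

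For (E1), apply (4.1) with $A=S$, $m=\Lambda=1$ and a large bounded $N$. This gives $e(\bar S)^C\ge|\bar S|/2$. Since $|\bar S|\ge3$, we get $e(\bar S)\ge|\bar S|^c$.

For (E2), fix $\eta>0$ and apply Lemma 5.1 to $\bar S$. Put $N=\lceil\eta m/c_0\rceil$ and $\Lambda=\max(1,C_0c_0/\eta)$. Choose $m_0$ beforehand so that $N_0(d,\Lambda)\le N\le2\eta m/c_0$ and $\log2\le\eta m$ whenever $m\ge m_0$. Apply (4.1) to a lift of $A$, and use $e(\bar S)\le k$. We obtain
$$\log e(\bar S)\ge\tfrac1R\log|\bar S^R|-2\eta-C\eta\log k .$$
Taking $\eta$ small proves (E2).

**Finite extensions.** Let $\mathcal C_d$ be the class of groups $\Gamma$ that have a normal subgroup $\Gamma_0$ of index at most $d$ isomorphic to $\langle\bar S_0\rangle$, for some dense set $S_0$ in a group $G$ as in Section 3. We show that (E1) and (E2) hold uniformly on $\mathcal C_d$.

Let $S$ generate $\Gamma$. Choose a set $Q\subset S^d$ of coset representatives containing $1$, and put $T_\ell=S^{\ell+2d}\cap\Gamma_0$. Schreier rewriting gives $S^{\ell n}\subset T_\ell^nQ$. So $T_\ell$ generates $\Gamma_0$. Clearly $e(T_\ell)\le e(S)^{\ell+2d}$.

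Since $|T_1|\ge\max(3,|S|/d)$, (E1) for $T_1$ implies (E1) for $S$. Now let $|S|\le k$, and apply (E2) to $T_\ell$ with error $1$ and radius $R'=R(d,k^{\ell+2d},1)$. This gives
$$\log e(S)\ge\frac{\log|S^{\ell R'}|}{\ell R'}-\frac{1+\log d+2d\log k}{\ell}.$$
Taking $\ell$ large proves (E2). Theorem E now follows from the next lemma.

**Lemma 5.2.** Let $\Gamma\le\mathrm{GL}_d(\Omega)$ be finitely generated and not virtually solvable. It has a virtually solvable normal subgroup $\Gamma_1$ with $\Gamma/\Gamma_1\in\mathcal C_{d'}$, where $d'$ depends only on $d$. If the Zariski closure of $\Gamma$ has reductive identity component, then $e(S)=e(S\bmod\Gamma_1)$ for every generating set $S$.

*Proof.* Let $\mathbf H$ be the Zariski closure, and let $\mathbf Q$ be the quotient of $\mathbf H^0$ by its solvable radical. Let $\mathbf M$ be the kernel of the conjugation action of $\mathbf H$ on $\mathbf Q$. The group $\mathbf M\cap\mathbf H^0$ is the preimage of the centre of $\mathbf Q$, so $\Gamma_1=\Gamma\cap\mathbf M$ is virtually solvable.

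The inner automorphisms of $\mathbf Q$ form the group $G/Z$, where $G$ is the simply connected cover. Their index among all algebraic automorphisms is at most the number of symmetries of the Dynkin diagram. Since $\Gamma\cap\mathbf H^0$ is dense in $\mathbf H^0$, we get $\Gamma/\Gamma_1\in\mathcal C_{d'}$.

If $\mathbf H^0$ is reductive, the map $\mathbf H\to\mathbf H/\mathbf M\times\mathbf H/[\mathbf H^0,\mathbf H^0]$ has finite kernel. The image of $\Gamma$ in the second factor is virtually abelian, so it has polynomial growth. ∎

**Remark 5.3.** The estimates (E1) and (E2) also hold uniformly on $\mathcal S_d$. Indeed, its members are central extensions of groups in $\mathcal C_d$ with kernel of bounded order, and $R$ may be replaced by any multiple.

## 6. Well-ordering

A *$k$-marked group* is a quotient of the free group $F_k$. Its generating set consists of $1$, the images of the generators, and their inverses. Marked groups form a compact space, in which two points are close when they have the same short relations.

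Let $\mathcal L_{k,D}$ be the set of $k$-marked groups that embed in $\mathrm{GL}_D$ over some field. Every group in $\mathcal C_d$ or $\mathcal S_d$ is linear of degree bounded in terms of $d$. For $\mathcal C_d$, let $G/Z$ act by conjugation on $\bigoplus_i\operatorname{End}V^{(i)}$ and induce.

The next lemma is standard; for (2), compare Ould Houcine [OH]. We write $X^{(j)}$ for the $j$-th derived set of $X$.

**Lemma 6.1.**

1. If $\Gamma_n\in\mathcal L_{k,D}$ converge to $\Gamma_\infty$, then $\Gamma_n$ is a marked quotient of $\Gamma_\infty$ for large $n$.
2. $\mathcal L_{k,D}$ is compact, and $\mathcal L_{k,D}^{(j)}=\emptyset$ for some finite $j$.

*Proof.* Let $\mathcal R$ be the coordinate ring of $\mathrm{GL}_D^k$ over $\mathbb Z$. It is Noetherian of finite Krull dimension. For $w\in F_k$, let $I_w$ be the ideal generated by the entries of $w-1$, evaluated on the universal matrices. Each prime $\mathfrak p$ defines a marked group with relations $\{w:I_w\subset\mathfrak p\}$. These are exactly the points of $\mathcal L_{k,D}$.

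The sum of the ideals $I_w$ over all relations of $\Gamma_\infty$ equals a finite subsum. This proves (1).

With the constructible topology, $\operatorname{Spec}\mathcal R$ is compact Hausdorff and maps continuously onto $\mathcal L_{k,D}$. The set $V(\mathfrak p)$ is an open neighbourhood of $\mathfrak p$, and its other points $\mathfrak q$ satisfy $\dim\mathcal R/\mathfrak q<\dim\mathcal R/\mathfrak p$. By induction, points of the $j$-th derived set satisfy $\dim\mathcal R/\mathfrak p\ge j$. Finally, a continuous map $\phi$ between compact Hausdorff spaces satisfies $\phi(X)^{(j)}\subset\phi(X^{(j)})$. ∎

**Lemma 6.2.** Suppose marked groups $(\Gamma_n,S_n)$ in $\mathcal C_d$ or $\mathcal S_d$ converge to $(\Gamma_\infty,S)$. Then $e(S_n)\le e(S)$ for large $n$, and $e(S_n)\to e(S)$.

*Proof.* The inequality follows from Lemma 6.1(1). For large $n$ we have $|S_n^R|=|S^R|\ge e(S)^R$. So (E2) gives $\log e(S_n)\ge\log e(S)-\varepsilon$. ∎

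We also use an elementary fact: a bounded well-ordered set of reals has order type at least $\omega^j$ if and only if its $j$-th derived set in $\mathbb R$ is nonempty.

*Proof of Theorem A.* The virtually solvable groups in the statement are virtually abelian, so they have growth rate $1$. By Lemma 5.2, it suffices for well-ordering and the upper bound to consider the class $\mathcal C_{d'}$.

Suppose $e(S_n)$ is strictly decreasing. By (E1), the sizes $|S_n|$ are bounded. So a subsequence converges as marked groups. By Lemma 6.2, its growth rates converge to a number that is eventually an upper bound for them. This is impossible for a strictly decreasing sequence, so $\Theta_d$ is well-ordered.

Fix $b>1$. By (E1), all rates in $[1,b]$ come from $k$-marked groups for a single $k$. By (E2), $\log e$ is uniformly continuous on the $k$-marked members of $\mathcal C_{d'}$. It therefore extends continuously to their closure, which lies in some $\mathcal L_{k,D}$. By Lemma 6.1(2), some finite derived set of the image is empty. Hence $\Theta_d\cap[1,b]$ has order type less than $\omega^\omega$, and $\Theta_d$ has type at most $\omega^\omega$.

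The matching lower bound is proved in Section 7 for each group in $\mathcal S_3$, in particular for $\mathrm{SL}_2(\mathbb Z)$. ∎

## 7. Simple Zariski closure

### Proof of Theorem F

Finite normal subgroups do not affect growth rates. So by Lemma 3.2 we may assume that $\Gamma\le G(K)$, with $G$ simply connected, $K$ a global field, and some eigenvalue of positive height. In this proof, constants may depend on $\Gamma$, $S$ and $N$.

The subgroup $N$ is Zariski dense, since its closure is infinite and normal in $G$. Let $\Sigma$ be the set of places at which $\Gamma$ is unbounded. It is finite and nonempty.

*Step 1: proximal elements.* Let $v\in\Sigma$, and choose a basis of $\operatorname{End}V$ inside $\pi(N)$. If $N$ were bounded at $v$, the $\Gamma$-conjugates of this basis would be bounded, and then $\Gamma$ would be bounded too. So $N$ is unbounded. By nondegeneracy of the trace form, its traces are unbounded. Hence some $a_v\in N$ has an eigenvalue of absolute value greater than $1$.

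In a suitable exterior power of $V$, the element $a_v$ has a unique eigenvalue $\lambda$ of largest absolute value, and $\lambda$ is simple. In particular $\lambda\in K_v$. Let $\rho_v$ be the irreducible subquotient in which $\lambda$ occurs. It is a nontrivial representation defined over the prime field. The matrices $\lambda^{-m}\rho_v(a_v)^m$ converge to a rank one projection $\phi_v(\cdot)z_v$. Let $\mathbb P_v$ be the projective space of $\rho_v$ over $K_v$.

*Step 2: distance from scalars.* There is $c>0$ such that every noncentral $y\in\Gamma$ satisfies
$$\operatorname{dist}_v(\rho_v(y),\text{scalars})\ge c\|\rho_v(y)\|_v$$
for some $v\in\Sigma$.

Indeed, since determinants equal $1$, this holds whenever $\|\rho_v(y)\|_v$ is large for some $v\in\Sigma$. By the Cartan decomposition, the remaining $y$ have bounded height. For such a $y$ and a fixed $v\in\Sigma$, some off-diagonal entry of $\rho_v(y)$, or some difference of diagonal entries, is nonzero. It has bounded height, so the product formula bounds its absolute value at $v$ from below.

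*Step 3: small open sets.* An endomorphism that has every $\rho_v(x)z_v$, $x\in G$, as an eigenvector is scalar. This holds because $G$ is connected and $\rho_v$ is irreducible. Since $N$ is dense, finitely many vectors $z_{v,b}=\rho_v(b)z_v$ with $b\in N$ already force this. In other words, the linear map $Y\mapsto(Yz_{v,b}\wedge z_{v,b})_b$ has the scalars as its kernel.

By Step 2, every noncentral $y\in\Gamma$ therefore satisfies $\|\rho_v(y)z_{v,b}\wedge z_{v,b}\|_v\ge c'\|\rho_v(y)\|_v$ for one of finitely many pairs $(v,b)$. Choose small enough neighbourhoods $U_{v,b}\subset\mathbb P_v$ of the points $[z_{v,b}]$. Then:

**(a)** Every noncentral $y\in\Gamma$ satisfies $yU_{v,b}\cap U_{v,b}=\emptyset$ for some $(v,b)$.

**(b)** There is a finite set $F\subset N$ such that, for every $(v,b)$, each point of $\mathbb P_v$ is moved into $U_{v,b}$ by some element of $F$.

For (b), take finitely many $b'\in N$ such that the forms $\phi_v\circ\rho_v(b')$ span the dual space. Then use the elements $ba_v^mb'$ for one large $m$.

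*Step 4: expansion.* For every $J$ there is $W$ such that, for all distinct $p_1,\dots,p_W\in\Gamma$ and all finite $Y\subset\Gamma$,
$$\Big|\bigcup_tp_tFp_t^{-1}Y\Big|\ge\frac J{|F|}|Y|.\tag{7.1}$$

To see this, first discard indices so that the $p_t$ are distinct modulo the centre. Colour each pair $t<t'$ by a pair $(v,b)$ given by (a) for $p_t^{-1}p_{t'}$. For large $W$, Ramsey's theorem gives a set $I$ of $J$ indices and a single $U=U_{v,b}$ such that the sets $p_tU$, $t\in I$, are pairwise disjoint.

Fix $\zeta\in\mathbb P_v$. For each $(t,y)\in I\times Y$, choose $f\in F$ with $fp_t^{-1}y\zeta\in U$. The element $\gamma=p_tfp_t^{-1}y$ determines $t$, since $\gamma\zeta\in p_tU$. Together with $f$, it also determines $y$. This proves (7.1).

*Step 5: insertion.* If $\Gamma/N$ is finite, the theorem follows from (E1). Otherwise, sphere sizes in $\Gamma/N$ are submultiplicative, so the sphere of radius $n$ has at least $e(S\bmod N)^n$ elements.

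Let $F\subset S^L$. For each element of the sphere of radius $mW$, choose a geodesic word. Its prefixes $p_1,\dots,p_{mW}\in\Gamma$ are distinct. Let $A_j$ be the union of the sets $p_tFp_t^{-1}$ over $(j-1)W<t\le jW$.

By (7.1), the set $A_1\cdots A_mp_{mW}$ has at least $(J/|F|)^m$ elements. Each arises by inserting $m$ elements of $F$ into the word. So each has length at most $m(W+L)$ and projects to the chosen element of $\Gamma/N$. Hence
$$e(S)^{W+L}\ge\frac J{|F|}\,e(S\bmod N)^W .$$
Choosing $J>|F|\,e(S)^L$ finishes the proof. ∎

### Proof of Theorem B

A finite normal subgroup of a group in $\mathcal S_d$ is central in the ambient algebraic group, because that group is connected and normalises it.

*Order type.* Let $\Gamma$ be dense in the simple group $G$ over $\Omega$. Let $x$ be the generic point of $G$, viewed over the algebraic closure of $\Omega(G)$. Then $\Gamma^+=\langle\Gamma,x\rangle$ lies in $\mathcal S_d$.

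Each $\gamma\in\Gamma$ defines a retraction $\phi_\gamma:\Gamma^+\to\Gamma$ by $x\mapsto\gamma$. Its kernel contains the noncentral element $x\gamma^{-1}$, so it is infinite. Each nontrivial element of $\Gamma^+$ survives for all $\gamma$ in a nonempty Zariski-open set. So some sequence $\phi_{\gamma_n}$ is eventually injective on each finite set.

Let $T$ generate $\Gamma^+$. Theorem F gives $e(\phi_{\gamma_n}T)<e(T)$, and Lemma 6.2 gives $e(\phi_{\gamma_n}T)\to e(T)$. Thus $\xi(\Gamma^+)\subset\xi(\Gamma)^{(1)}$. Iterating, every finite derived set of $\xi(\Gamma)$ is nonempty. So the order type is at least $\omega^\omega$, and Section 6 gives equality.

*Finiteness.* Suppose infinitely many pairwise non-isomorphic pairs $(\Gamma_n,S_n)$ have the same growth rate. By (E1), we may assume that they converge as marked groups to some $(\Gamma_\infty,S)$. We may also assume that $\Gamma_n$ is dense in $\mathbf G(\Omega_n)$ for a single Chevalley group scheme $\mathbf G\subset\mathrm{GL}_D$.

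The group $\Gamma_\infty$ embeds in $\mathbf G(\Omega^*)$, where $\Omega^*$ is an ultraproduct of the $\Omega_n$. It is Zariski dense. Indeed, represent a polynomial vanishing on $\Gamma_\infty$ by polynomials over the $\Omega_n$ of the same degree. Almost all of them vanish on $S_n^L$, with $L$ as in Lemma 3.1, and hence on $\mathbf G(\Omega_n)$.

By Lemmas 6.1 and 6.2, for large $n$ the group $\Gamma_n$ is a marked quotient of $\Gamma_\infty$ with the same growth rate. By Theorem F the kernel is finite, so it lies in the finite centre of $\mathbf G(\Omega^*)$. Convergence then makes the kernel trivial for large $n$, a contradiction. ∎

### Proof of Corollary C

The adjoint representation has finite kernel, so $\xi(\Gamma)=\xi(\operatorname{Ad}\Gamma)$. By Borel density, $\operatorname{Ad}\Gamma$ has semisimple Zariski closure, so Theorem A applies. If $\Gamma$ is irreducible, then $\operatorname{Ad}\Gamma$ projects injectively to each simple factor. It is thus Zariski dense in a simple complex group, and Theorem B applies.

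Every finite volume hyperbolic 3-manifold group lies in $\mathrm O(3,1)\subset\mathrm{GL}_4(\mathbb C)$, and its Zariski closure has semisimple identity component. So the sets in part 2 lie in $\Theta_4$. Each contains $\xi(\Gamma)$ for a closed orientable manifold group $\Gamma$, and this has type $\omega^\omega$ by part 1. ∎

## 8. Proof of Theorem D

The group $\Gamma=\mathbb Z^3\wr\mathbb Z$ is generated by the affine maps $x\mapsto\tau x$ and $x\mapsto x+c_i$, where $\tau,c_1,c_2,c_3$ are algebraically independent reals. So it embeds in $\mathrm{GL}_2(\mathbb R)$. We will express some of its growth rates through weighted counts of matchings on cylinders.

### Matchings on cylinders

For a finite graph $X$ and $\lambda>0$, put $\mathcal Z(X)=\sum_M\lambda^{|M|}$, the sum being over all matchings. Deleting an edge lowers $\log\mathcal Z$ by at most $\log(1+\lambda)$.

Let $n\ge3$ be odd. Let $X_{n,j}$ be the quotient of the square grid $\mathbb Z^2$ by the translation $j(n,-1)$. It is bipartite. Let $X_{n,j}[L]$ be the subgraph induced on the $jL$ vertices $(x,y)$ with $0\le x+ny<L$. By superadditivity, the limit
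$$\varphi_{n,j}(\lambda)=\lim_{L\to\infty}\frac{\log\mathcal Z(X_{n,j}[L])}{jL}$$
exists. It is nonnegative and $\frac12$-Lipschitz in $\log\lambda$. The graph $X_{n,1}$ has vertex set $\mathbb Z$ and edges $\{x,x+1\}$ and $\{x,x+n\}$.

**Lemma 8.1.** As $jn\to\infty$, $\varphi_{n,j}(\lambda)$ converges to a limit $\varphi_\infty(\lambda)$. Moreover $\varphi_{n,1}(\lambda)>\varphi_\infty(\lambda)$ for every odd $n\ge3$.

*Proof.* The strip $0\le x<jn$ is a fundamental domain. For large $L$, deleting $O(1/k+k/(jn))$ edges per vertex cuts $X_{n,j}[L]$ into $k\times k$ squares and isolated vertices. So $\varphi_{n,j}$ is within $O_\lambda(1/k+k/(jn))$ of a number depending only on $k$ and $\lambda$. This proves convergence.

For the inequality we use Csikvári's double cover argument [Cs]. Let $X'$ be a double cover of a finite bipartite graph $X$. A matching of $X'$ projects to a disjoint union of doubled edges, paths and even cycles. A doubled edge has one matching above it, and a path has two. A cycle has two if it lifts to closed cycles, and none otherwise. Comparing with the trivial cover gives
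$$\mathcal Z(X')/\mathcal Z(X)^2=\mathbb P\big(\text{every cycle of }M\cup M'\text{ lifts to closed cycles}\big),$$
where $M,M'$ are independent random matchings of $X$ with weights $\lambda^{|M|}$. Hence $\varphi_{n,2j}\le\varphi_{n,j}$, and so $\varphi_{n,2}\ge\varphi_\infty$.

In $X_{n,1}$, the cycle $x,x+1,\dots,x+n,x$ does not lift to a closed cycle in $X_{n,2}$. Take these cycles for $x\in4n\mathbb Z$. The sets of edges touching them are pairwise disjoint. Condition on $M$ and $M'$ outside the edges touching one such cycle. The probability that they restrict to its two alternating matchings is then at least
$$p=\lambda^{n+1}(1+\lambda)^{-8(n+1)}.$$
So for $X=X_{n,1}[L]$ the displayed ratio is at most $(1-p)^{\lfloor L/4n\rfloor}$. Thus $\varphi_{n,2}<\varphi_{n,1}$. ∎

### The generating sets

Identify the base group of $\Gamma$ with the free abelian group on the vertices $a_x$ and the edges $b_e$ of $X_{n,1}$, with the stable letter $t$ acting by translation. There are three orbits, so this gives the same group for every $n$.

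Let $S_n$ consist of $1$, $t^{\pm1}$, $\pm a_0$, and the elements
$$\pm(b_e+ia_x+ja_y),\qquad i,j\in\{0,1\},\quad e=\{x,y\}\in\big\{\{0,1\},\{0,n\}\big\}.$$

Let $\|\cdot\|$ be word length in the base group with respect to all translates of these base generators. For $u=\sum s_xa_x+\sum m_eb_e$ we claim that
$$\|u\|=\sum_e|m_e|+\sum_x\operatorname{dist}\Big(s_x,\Big[-\sum_{e\ni x}m_e^-,\ \sum_{e\ni x}m_e^+\Big]\Big).\tag{8.1}$$
Indeed, using exactly $|m_e|$ generators on each edge produces any integers in the displayed intervals, independently at each vertex. An extra cancelling pair on an edge costs $2$. It saves at most $1$ at each of the two endpoints, so it never helps.

Fix $0<z<1$, and let $P_L(z)=\sum z^{\|u\|}$, summed over all $u$ supported on $X_{n,1}[L]$. Put $q=\sum_{m\in\mathbb Z}z^{|m|}=\frac{1+z}{1-z}$. Summing over the $s_x$ in (8.1) gives
$$P_L(z)=\sum_{(m_e)}z^{\sum|m_e|}\prod_x\Big(q+\sum_{e\ni x}|m_e|\Big).$$
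Regard the $m_e$ as independent random variables with law $z^{|m|}/q$. Let $\mu$ and $\nu>0$ be the mean and variance of $|m_e|$. Expand the product in the centred variables $|m_e|-\mu$. A term has nonzero expectation only if each edge in it is chosen by both of its endpoints. Hence
$$P_L(z)=q^{\#\text{edges}}\sum_M\nu^{|M|}\prod_{x\text{ unmatched}}(q+\mu\deg x).$$
All but at most $2n$ vertices have degree $4$. Therefore
$$\Psi_n(z):=\log z+\lim_L\frac{\log P_L(z)}L=\log\big(zq^2(q+4\mu)\big)+\varphi_{n,1}\Big(\frac\nu{(q+4\mu)^2}\Big).$$
Define $\Psi_\infty$ in the same way using $\varphi_\infty$. By Lemma 8.1, $\Psi_n>\Psi_\infty$ and $\Psi_n\to\Psi_\infty$ pointwise.

All these functions are continuous on $(0,1)$, and each is $\log z$ plus a non-decreasing function. They tend to $-\infty$ at $0$ and to $+\infty$ at $1$. So they have unique zeros $z_n$ and $z_\infty$, and
$$z_n<z_\infty,\qquad z_n\to z_\infty .$$

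It remains to check that $e(S_n)=1/z_n$. If $u$ is supported on $X_{n,1}[L]$, then $ut^L$ has $S_n$-length at most $L+\|u\|$. So the growth series $\sum_\gamma z^{|\gamma|}$ is at least $z^LP_L(z)$ for every $L$. It therefore diverges when $\Psi_n(z)>0$.

Conversely, suppose a geodesic word for $\gamma=ut^m$ visits exactly $L$ positions in $\mathbb Z$. These form an interval containing $0$ and $m$. We have $|\gamma|\ge L-1+\|u\|$, and $u$ is supported on a translate of $X_{n,1}[L+n]$ determined by that interval. So the growth series is at most $\sum_LL^2z^{L-1}P_{L+n}(z)$, which converges when $\Psi_n(z)<0$.

Thus $e(S_n)=1/z_n$. These numbers converge to $1/z_\infty$ strictly from above, so they contain a strictly decreasing subsequence. ∎
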